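# Meromorphic continuation of Selberg and Ruelle zeta functions for geometrically finite and relatively Anosov groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Selberg and Ruelle zeta functions of every non-elementary geometrically finite locally symmetric space of rank one extend meromorphically to ℂ. The dimension and the ranks and holonomies of the cusps are arbitrary, and non-unitary twists are allowed. We deduce this from the same result for multivariable zeta functions of relatively Anosov representations.

## 1. Introduction

### 1.1 Results

Let $G$ be a real linear algebraic group whose Lie algebra is simple of real rank one, such as the isometry group of a real, complex, quaternionic or octonionic hyperbolic space. Let $MAN$ be a minimal parabolic subgroup. Write $A=\exp(\mathbb RH)$, where $\operatorname{ad}H$ has eigenvalues $1$ and possibly $2$ on $\mathfrak n$.

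Let $\Gamma\subset G$ be discrete, non-elementary and geometrically finite. A loxodromic $\gamma\in\Gamma$ is conjugate in $G$ to $m_\gamma a_\gamma$, with $m_\gamma\in M$, $a_\gamma=\exp(\ell(\gamma)H)$ and $\ell(\gamma)>0$. Let $n(\gamma)$ be the index of $\langle\gamma\rangle$ in its centralizer in $\Gamma$.

A finite-dimensional complex representation $\chi$ of $\Gamma$ is *non-expanding* if all eigenvalues of $\chi(p)$ have modulus one for every parabolic $p$. For a finite-dimensional representation $\sigma$ of $M$, put

$$\zeta(s;\sigma,\chi)=\exp\Big(-\sum_{[\gamma]}\frac{\operatorname{tr}\chi(\gamma)\operatorname{tr}\sigma(m_\gamma)}{n(\gamma)}e^{-s\ell(\gamma)}\Big),$$

$$Z(s;\sigma,\chi)=\exp\Big(-\sum_{[\gamma]}\frac{\operatorname{tr}\chi(\gamma)\operatorname{tr}\sigma(m_\gamma)\,e^{-s\ell(\gamma)}}{n(\gamma)\det(1-\operatorname{Ad}(m_\gamma a_\gamma)|_{\bar{\mathfrak n}})}\Big).$$

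Sums over $[\gamma]$ always run over loxodromic conjugacy classes. For torsion-free $\Gamma$ these are the usual Ruelle and Selberg Euler products over primitive closed geodesics.

**Theorem A.** *For every such $\Gamma$, every $\sigma$ and every non-expanding $\chi$, both series converge for large $\operatorname{Re}s$, and $\zeta(s;\sigma,\chi)$ and $Z(s;\sigma,\chi)$ extend meromorphically to $\mathbb C$.*

Theorem A follows from a result in arbitrary rank. The definitions are recalled in §2.

**Theorem B.** *Let $\Gamma$ be a non-elementary relatively hyperbolic group, let $\rho_1,\dots,\rho_r$ be relatively $P_1$-Anosov representations, and let $\chi$ be non-expanding. Let $\ell_\nu(\gamma)$ be the logarithm of the spectral radius of $\rho_\nu(\gamma)$, and write $s\cdot\ell=\sum s_\nu\ell_\nu$. Then*

$$\zeta(s,\chi)=\exp\Big(-\sum_{[\gamma]}\frac{\operatorname{tr}\chi(\gamma)}{n(\gamma)}e^{-s\cdot\ell(\gamma)}\Big)$$

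*converges when all $\operatorname{Re}s_\nu$ are large, and extends meromorphically to $\mathbb C^r$. If $b\in\mathbb R^r$ and $b\cdot\ell\ge\varepsilon\ell_1$ for some $\varepsilon>0$, then $z\mapsto\zeta(zb,\chi)$ converges for large $\operatorname{Re}z$ and extends meromorphically to $\mathbb C$.*

Taking exterior powers, this covers the spectral radius, Hilbert and simple root length spectra of cusped Hitchin representations.

### 1.2 Previous results

* **No cusps.** Continuation goes back to Selberg, Ruelle [Ru] and Fried [Fr]. For convex cocompact hyperbolic manifolds the divisor is known [PP, BO].
* **Finite volume.** Results based on the trace formula include [GW, GP, Pf].
* **Geometrically finite surfaces.** The untwisted case is in [Gu, BJP], and unitary twists are in [DP]. Fedosova and Pohl [FP] treat non-expanding twists, assuming a "strict transfer operator approach", which is known to exist for a large class of surfaces [PW]. They also show that the non-expanding condition is necessary for convergence. The 2026 survey [Po] describes the convergence question for such twists in higher dimension as ongoing work.
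* **Infinite volume with cusps, in dimension at least three.** Guillarmou and Mazzeo [GM] continued the resolvent on real hyperbolic manifolds. Borthwick and Guillarmou [BG, §1] raise the problem for the Selberg zeta function: "the meromorphic extension of this function and the analysis of its zeros are not done yet."
* **Higher rank.** Continuation is known for Anosov representations, which have no cusps, in one variable [DMS] and in several [GLW].

Theorem A settles the continuation problem of [BG], with no Diophantine condition on the cusps. To my knowledge it is new already for general Kleinian groups with rank one cusps and trivial twists. It also removes the hypothesis from the continuation theorem of [FP]. Theorem B extends the continuation of zeta functions in [DMS, GLW] to groups with cusps. We do not determine the divisors or prove growth bounds.

### 1.3 Method

Deitmar and Monheim [DM] cut words in a Fuchsian group into *tranches*, treating a whole cusp excursion as one letter. (Eichler [Ei] used a similar block length.) The number of tranches is at most linear in the distance travelled. Hence a twist that is tame at the cusps grows at most exponentially, and their Eisenstein series converge.

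We turn this estimate into an exact identity, in any dimension. Each closed orbit is cut at randomly chosen crossings of a section, and the probabilities of all cuttings sum to one. This replaces a Markov partition. The possible tranches form a finite set together with finitely many cosets of parabolic subgroups. Their transfer operator therefore continues meromorphically once certain Dirichlet series over nilpotent groups do. Non-unitary twists then remove the denominators from its traces, so we use them even when $\chi$ is trivial.

We also borrow the flow space of [BCLS], Rugh's mixed coordinates [Rg], Jézéquel's use of Gevrey regularity to obtain trace class operators [Je], and Mayer's Taylor expansion at a cusp [Ma]. Resolution of singularities enters as in [At]. It was applied to peripheral Poincaré series in [CZZ].

## 2. Preliminaries

**Relatively hyperbolic groups.** The group $\Gamma$ and its peripheral subgroups are finitely generated and infinite. Let $\partial$ be the Bowditch boundary and $\partial^{(2)}$ the set of pairs of distinct points. We use these standard facts [Bo, Tu].

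* **(H1)** $\Gamma\sqcup\partial$ is a metrizable equivariant compactification of $\Gamma$. If $g_n\to a\in\partial$ and $g_n^{-1}\to b$, then $g_nz_n\to a$ whenever $z_n\to z\ne b$ in $\Gamma\sqcup\partial$.
* **(H2)** Each $c\in\partial$ is either conical or parabolic, and not both. *Conical* means that there are $k_n\to c$ such that $k_n^{-1}c$ and $k_n^{-1}$ have distinct limits. If $c$ is *parabolic*, its stabilizer $P_c$ is conjugate to a peripheral subgroup, accumulates only at $c$, and acts cocompactly on $\partial\setminus\{c\}$.
* **(H3)** $\Gamma$ acts cocompactly on $\partial^{(2)}$.
* **(H4)** An element $\gamma$ of infinite order is either parabolic, meaning that it lies in some $P_c$, or loxodromic, meaning that $\gamma^{\pm n}\to\gamma^\pm$ with $\gamma^+\ne\gamma^-$. In the second case $n(\gamma)<\infty$.

**Relatively Anosov representations.** Let $\rho:\Gamma\to GL(V)$ be a real representation with $|\det\rho|=1$ and $\dim V\ge2$. Following [ZZ], it is *relatively $P_1$-Anosov* if there are continuous equivariant maps $\xi:\partial\to\mathbb P(V)$ and $\xi^*:\partial\to\mathbb P(V^*)$ such that:

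* $\xi(x)\not\subset\ker\xi^*(y)$ for $x\ne y$ (we say that they are *transverse*);
* if $g_n\to a\in\partial$ and $g_n^{-1}\to b$, then $\rho(g_n)\to\xi(a)$ locally uniformly on the lines transverse to $\xi^*(b)$.

Any limit point $E$ of $\rho(g_n)/\|\rho(g_n)\|$ then has image $\xi(a)$. Its kernel is $\ker\xi^*(b)$. Indeed, take a linear form $\beta$ that is nonzero on $\xi(a)$. The hyperplanes $\ker(\beta\circ\rho(g_n))$ accumulate on $\ker E$, so no line in $\ker E$ is transverse to $\xi^*(b)$.

Thus $E$ is unique up to sign. We replace each $\rho_\nu$ by $\rho_\nu\otimes\rho_\nu$, which doubles $\ell_\nu$ and removes the sign. For each $\rho=\rho_\nu$ and any norm we then have

$$\|\rho(g_n)\|\to\infty,\qquad \frac{\rho(g_n)}{\|\rho(g_n)\|}\to E,\qquad \operatorname{im}E=\xi(a),\quad\ker E=\ker\xi^*(b).\tag{1}$$

Applying (1) to both factors of $g_n^{-1}g_n=1$ gives $\xi(a)\subset\ker\xi^*(a)$. Hence $\xi$ and $\xi^*$ are injective.

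We quote three facts from [ZZ]. The representation $\rho$ is non-expanding. Each $P_c$ is virtually nilpotent. For loxodromic $\gamma$, the matrix $\rho(\gamma)$ is proximal, with attracting line $\xi(\gamma^+)$ and repelling hyperplane $\ker\xi^*(\gamma^-)$. After our squaring, its top eigenvalue is positive.

Put $F^+=\prod_\nu\mathbb P(V_\nu)$ and $F^-=\prod_\nu\mathbb P(V_\nu^*)$, both of dimension $d$. We regard $\partial$ as a subset of each, and $\partial^{(2)}$ as a subset of $F^+\times F^-$. Transversality means transversality in every factor.

**Gevrey functions.** A function on a real-analytic manifold is *Gevrey* if locally $|\partial^\beta f|\le C^{|\beta|+1}\beta!^2$. This class admits partitions of unity and is closed under products, composition and implicit functions [Ko]. A function on a subset is Gevrey if it is locally the restriction of a Gevrey function. If it has compact support, a partition of unity extends it to the manifold, with support in any given neighbourhood of its support.

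## 3. Tranches

Let $\mathcal M$ be the analytic manifold of triples $u=(u^+,u^-,\pm v)$, where $u^\pm\in F^\pm$ are transverse and $v\in V_1$ spans the first component of $u^+$. Let $\alpha\in V_1^*$ span the first component of $u^-$, with $|\alpha(v)|=1$. The flow $\phi_t$ multiplies $v$ by $e^t$, and hence $\alpha$ by $e^{-t}$. It commutes with $\Gamma$.

We work on the closed invariant set $U=\{u:u^\pm\in\partial\}$. An *orbit* is a flow line in $U$. By (H3), there is a compact $K_0\subset U$ such that every orbit meets $\Gamma K_0$.

**Lemma 1.** *Let $u_n\to u$ and $u'_n\to u'$ in $U$, with $g_nu'_n=\phi_{t_n}u_n$. Then $g_n\to\infty$ if and only if $|t_n|\to\infty$. If $t_n\to+\infty$, then*

$$g_n\to u^+,\qquad g_n^{-1}\to u'^-,\qquad e^{t_n}\asymp\|\rho_1(g_n)\|.$$

*If $t_n\to-\infty$, then $g_n\to u^-$. In particular, $\Gamma$ acts properly on $U$.*

*Proof.* Up to sign, $g_nv'_n=e^{t_n}v_n$ and $g_n\alpha'_n=e^{-t_n}\alpha_n$. If $g_n$ is constant along a subsequence, then $t_n$ is bounded along it. So it suffices to treat a subsequence with $g_n\to a\in\partial$ and $g_n^{-1}\to b$. Exchanging the roles of $u_n$ and $u_n'$ if necessary, assume $t_n\ge0$.

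Then $g_n^{-1}v_n$ and $\alpha'_n\circ g_n^{-1}$ are bounded. By (1) for $g_n^{-1}$, this forces $u^+=a$ and $u'^-=b$. Hence $u'^+\ne b$, and $e^{t_n}\asymp|g_nv_n'|\asymp\|\rho_1(g_n)\|\to\infty$. ∎

A dot denotes differentiation along the flow.

**Lemma 2.** *There is a $\Gamma$-invariant Gevrey function $f:U\to\mathbb R$, compactly supported modulo $\Gamma$, such that every orbit contains a point where $f\in\mathbb Z$ and $|\dot f|>3$.*

*Proof.* Consider the locally finite sums $f=\sum_g h\circ g$ on $U$, with $h$ Gevrey and compactly supported in $\mathcal M$. Let $J_uf\in\mathbb R^D$ list the first $D=\dim\mathcal M+1$ flow derivatives of $f$ at $u$.

The stabilizer $\Gamma_u$ is finite and fixes the orbit of $u$ pointwise. If $h$ is supported near $u$, then $f=|\Gamma_u|h$ on this orbit near $u$. So $J_u$ is onto. By compactness, there is a finite-dimensional space $\mathcal V$ of such sums on which $J_u$ is onto for every $u\in K_0$.

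Near a point of $K_0$, extend a basis of $\mathcal V$ to $\mathcal M$. The equation $J_uf=0$ then defines a manifold of pairs $(u,f)$ of dimension $\dim\mathcal V-1$. Its projection to $\mathcal V$ is a null set. So some $f$ has $J_uf\neq0$ for all $u\in K_0$.

By compactness there is $\varepsilon>0$ such that each segment $\phi_{[0,1]}u$, $u\in K_0$, has a subsegment of length $\varepsilon$ on which $|\dot f|>\varepsilon$. Now multiply $f$ by a large constant. ∎

Let $S=\{u\in U:f(u)\in\mathbb Z,\ |\dot f(u)|\ge1\}$. It is closed, and compact modulo $\Gamma$. Since $\dot f$ and $\ddot f$ are bounded, there is $t_0>0$ such that $|\dot f|\ge\frac12$ within time $t_0$ of $S$, and successive visits to $S$ are at least $t_0$ apart.

Choose a Gevrey $\kappa:\mathbb R\to[0,1]$ that equals $0$ on $[-2,2]$ and $1$ outside $(-3,3)$. Define the *cutting probability* by $q=\kappa(\dot f)^2$ on $S$ and $q=0$ off $S$. Call an orbit segment a *tranche* if $q<1$ at all its interior points. The crossings in Lemma 2 persist on nearby orbits. Therefore:

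$$\text{if }z_n\to z\in U,\ t'_n\to-\infty,\ t''_n\to+\infty,\text{ then }\phi_{[t'_n,t''_n]}z_n\text{ is not a tranche for large }n.\tag{2}$$

**Lemma 3.** *Let $K\subset U$ be compact.*

*(a) The elements $g$ for which some tranche runs from $K$ to $gK$ lie in the union of a finite set and finitely many cosets $P_ch$.*

*(b) For each coset $P_ch$ there is $t_*$ such that every segment from $K$ to $gK$, with $g\in P_ch$, meets $S$ only within time $t_*$ of its ends.*

*Proof.* For parabolic $c$, we first find representatives $\mathcal R$ of $P_c\backslash\Gamma$ that do not accumulate at $c$. Represent $P_c$ by $1$. By (H2), we can represent every other coset by an $h$ with $hc$ in a fixed compact subset of $\partial\setminus\{c\}$. If such $h_n$ tended to $c$, then (H1) would force $h_n^{-1}\to c$. A subsequence of $k_n=h_n^{-1}$ would then make $c$ conical.

(a) By compactness, it suffices to treat tranches starting near a given $u\in K$. Put $c=u^+$. If the assertion fails, there are tranches from $u_n\to u$ to $\phi_{t_n}u_n=g_nu'_n$, with $u'_n\to u'$ and the $g_n$ distinct. If $c$ is parabolic, we may take the $g_n$ in distinct cosets of $P_c$. By Lemma 1, $t_n\to\infty$ and $g_n\to c$.

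Suppose $c$ is conical, with $k_j$ as in (H2). Then $k_j^{-1}(u^+,u^-)$ converges in $\partial^{(2)}$. So $k_j^{-1}\phi_{\tau_j}u$ converges in $U$ for suitable $\tau_j$, and Lemma 1 gives $\tau_j\to+\infty$. Choose $n(j)$ so large that $t_{n(j)}\ge2\tau_j$ and $k_j^{-1}\phi_{\tau_j}u_{n(j)}$ has the same limit. This contradicts (2).

Suppose $c$ is parabolic. Write $g_n=p_nh_n$, with $p_n\in P_c$ and $h_n\in\mathcal R$. Pass to a subsequence with $h_n\to a\in\partial\setminus\{c\}$ and $h_n^{-1}\to b$. Since $g_n\to c$, we have $p_n\to\infty$, and so $p_n^{\pm1}\to c$.

Consider the translated tranches from $p_n^{-1}u_n$ to $h_nu'_n$. Their backward limit points $p_n^{-1}u_n^-=h_nu_n'^-$ tend to $c\ne a$, which forces $u'^-=b$. Hence $u'^+\neq b$, and their forward limit points $h_nu_n'^+$ tend to $a$. So the points with $|v|=1$ on these orbits converge in $U$. By (1), $|p_n^{-1}\alpha_n|\to\infty$ and $|h_nv'_n|\to\infty$. The tranches therefore extend arbitrarily far on both sides of those points, contradicting (2).

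(b) Enlarging $K$, we may assume $h=1$ and $S\subset\Gamma K$. Suppose the assertion fails. After translating by $P_c$, we obtain segments passing successively through $p_nK$, $h_nK$ and $p'_nK$, with $p_n,p_n'\in P_c$, $h_n\in\mathcal R$, and both time gaps tending to infinity.

By Lemma 1, along a subsequence $h_n^{-1}p_n$ and $h_n^{-1}p_n'$ tend to distinct points of $\partial$. If $h_n$ is constant along a further subsequence, both limits equal $h_n^{-1}c$. Otherwise we may assume $h_n\to a\in\partial\setminus\{c\}$ and $h_n^{-1}\to b$, and both limits equal $b$ by (H1). Either case is a contradiction. ∎

## 4. An exact coding

**Lemma 4.** *There are $\theta<1$ and continuous $\Gamma$-invariant Euclidean norms $\|\cdot\|_u$ on $T_{u^\pm}F^\pm$, for $u\in S$, with the following property. If $u$ and $u'=\phi_tu$ lie in $S$ and $t>0$, then $\|\cdot\|_u\le\theta^2\|\cdot\|_{u'}$ on $T_{u^+}F^+$, and $\|\cdot\|_{u'}\le\theta^2\|\cdot\|_u$ on $T_{u^-}F^-$.*

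*Proof.* We treat $F^+$. The other case follows by reversing time. By properness, there are continuous invariant Euclidean norms $|\cdot|_u$ for $u\in U$. Let $\epsilon(T)$ be the supremum of $|w|_u/|w|_{\phi_tu}$ over $w\ne0$, $t\ge T$ and $u,\phi_tu\in\operatorname{supp}f$.

In Lemma 1 with $t_n\to+\infty$, we have $u'^+\ne\lim g_n^{-1}$. By (1), the derivative of $g_n$ at $u_n'^+$ tends to zero. Hence $\epsilon(T)\to0$ and $\epsilon(0)<\infty$. For $u\in S$ put

$$\|w\|_u^2=\int_{-\infty}^0\dot f(\phi_tu)^2\,|w|^2_{\phi_tu}\,dt.$$

Fix $T_0>0$ with $\epsilon(T_0)\le\frac12$. Cover the times $t\le-T$ spent in $\operatorname{supp}f$ by successive intervals $[t_j-T_0,t_j]$, where each $t_j$ is such a time and $t_{j+1}\le t_j-T_0$. At such times in the $j$-th interval, $|w|_{\phi_tu}\le\epsilon(0)2^{1-j}\epsilon(T)|w|_u$. So the integral converges uniformly and defines a continuous norm. Finally, the last $t_0$ units of time before $u'$ give

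$$\|w\|_{u'}^2-\|w\|_u^2\ge C^{-1}|w|_{u'}^2\ge C'^{-1}\|w\|_{u'}^2.\qquad∎$$

**Patches.** Near a point of $S$ with $|\dot f|>1$, the map $u\mapsto(u^+,u^-)$ is a homeomorphism onto an open subset of $\partial^{(2)}$, with Gevrey inverse. Choose finitely many small, relatively compact patches $S_i$ of this kind whose translates cover $S\cap\{|\dot f|\ge2\}$.

For each $i$, choose products of affine charts on $F^+$ and $F^-$. Identify them affinely with $\mathbb R^d$, so that the centre of the patch corresponds to the origin and its norms become the standard norm. Let $\Omega$ be the open ball of radius $\frac14$. We take the patches so small that, on $S_i$, both $u^\pm$ lie in $\Omega$ and the norms $\|\cdot\|_u$ are within a factor $\theta^{-1/2}$ of the standard norm.

Choose Gevrey functions $b_i\ge0$, compactly supported in $S_i$, such that $b(u)=\sum_{i,g}b_i(g^{-1}u)^2$ is positive on $S\cap\{|\dot f|\ge2\}$. Put $a_i=\kappa(\dot f)b_i/\sqrt b$. Then

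$$\sum_{i,g}a_i(g^{-1}u)^2=q(u).\tag{3}$$

**Edges.** An *edge* from $i$ to $j$ is a triple $e=(i,g,j)$ with $g\in\Gamma$. Suppose that $u\in S_i$, $u'\in S_j$ and $gu'=\phi_tu$ with $t>0$. We call $t$ the *transition time* and set

$$w_e(u^+,u^-)=a_i(u)\,a_j(u')\prod_{0<\tau<t}\big(1-q(\phi_\tau u)\big).$$

Set $w_e=0$ elsewhere on $\partial^{(2)}$.

This function is compactly supported and Gevrey. Indeed, the finitely many crossings of $S$ by a closed segment continue to nearby segments as solutions of $f\in\mathbb Z$, with Gevrey crossing times. These continuations keep their order and include every nearby crossing with $q\ne0$.

Let $\psi_e$ be the action of $g$ on $F^+$, from chart $j$ to chart $i$. Let $\eta_e$ be the action of $g^{-1}$ on $F^-$, from chart $i$ to chart $j$. Lemma 4 gives

$$\|D\psi_e(g^{-1}x)\|\le\theta,\qquad\|D\eta_e(y)\|\le\theta\qquad\text{for }(x,y)\in\operatorname{supp}w_e.\tag{4}$$

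A *cycle* $\mathbf e$ of length $n$ is a sequence of edges $e_a=(i_{a-1},g_a,i_a)$, $1\le a\le n$, with $i_n=i_0$. Put $\gamma_{\mathbf e}=g_1\cdots g_n$. If $\gamma_{\mathbf e}$ is loxodromic, let

$$w(\mathbf e)=\prod_{a=1}^n w_{e_a}\big((g_1\cdots g_{a-1})^{-1}(\gamma_{\mathbf e}^+,\gamma_{\mathbf e}^-)\big).$$

Otherwise let $w(\mathbf e)=0$.

**Proposition 5.** *For every loxodromic $\gamma$,*

$$\sum_{n\ge1}\frac1n\sum_{|\mathbf e|=n,\ \gamma_{\mathbf e}\in[\gamma]}w(\mathbf e)=\frac1{n(\gamma)}.$$

*Proof.* The element $\gamma$ translates the orbit $\mathcal A$ over $(\gamma^+,\gamma^-)$ by $\ell_1(\gamma)$. For a cycle in the sum, choose $h_0$ with $h_0\gamma_{\mathbf e}h_0^{-1}=\gamma$. There are $n(\gamma)$ choices modulo $\langle\gamma\rangle$. Put $h_a=h_0g_1\cdots g_a$. Then $n(\gamma)$ times the inner sum is a sum over sequences $(h_a,i_a)_{0\le a\le n}$ with $(h_n,i_n)=(\gamma h_0,i_0)$, taken modulo $\langle\gamma\rangle$.

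A sequence of nonzero weight determines points $u_0<\dots<u_n=\gamma u_0$ of $\mathcal A$, with $u_a\in h_aS_{i_a}$. Its weight is $\prod_{a<n}a_{i_a}(h_a^{-1}u_a)^2$ times the product of $1-q$ over the other crossings in one period. With the points fixed, summing over $(h_a,i_a)$ replaces each square by $q(u_a)$, by (3).

Let $\mathcal C$ be the finite set $(\mathcal A\cap S)/\langle\gamma\rangle$. Each $n$-element subset of $\mathcal C$ occurs with $n$ choices of $u_0$. So $n(\gamma)$ times the left side equals

$$\sum_{\emptyset\ne J\subset\mathcal C}\ \prod_Jq\prod_{\mathcal C\setminus J}(1-q)=1-\prod_{\mathcal C}(1-q).$$

This is $1$, because $q=1$ somewhere on $\mathcal A$. ∎

**Proposition 6.** *All edges with $w_e\not\equiv0$ lie in a set $\mathcal E$ that is the disjoint union of a finite set and finitely many cusp families. A cusp family consists of the edges $(i,g,j)$ with $i,j$ fixed and $g$ in a cofinite subset of a coset $P_ch$. Writing $c'=h^{-1}c$, it has these properties:*

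*(a) $c\in\Omega$ in the $i$-th chart of $F^+$, and $c'\in\Omega$ in the $j$-th chart of $F^-$.*

*(b) On $\partial^{(2)}$ we have $w_e(x,y)=B_1(x,y)B_2(g^{-1}x,g^{-1}y)$. Here $B_1$ and $B_2$ are Gevrey, independent of $g$, and compactly supported in $\Omega\times\Omega$ in charts $i$ and $j$ respectively.*

*(c) On $\operatorname{supp}B_1$ the second variable is transverse to $c$. On $\operatorname{supp}B_2$ the first variable is transverse to $c'$.*

*Proof.* Apply Lemma 3(a) to a compact $K$ containing the patches. Distinct cosets have finite intersection, by (H2). Fix $i,j$ and a coset $P_ch$ containing infinitely many $g$ with $w_{(i,g,j)}\not\equiv0$.

As $g\to\infty$ in this coset, $g\to c$ and $g^{-1}\to c'$. Consider $u,u'\in K$ with $gu'=\phi_tu$. By Lemma 1, the following limits hold uniformly: $|t|\to\infty$; if $t>0$, then $(u^+,u'^-)\to(c,c')$; if $t<0$, then $u^-\to c$. This gives (a).

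Choose $\varepsilon>0$ such that the two limit points of each element of $K$ are more than $3\varepsilon$ apart in $\partial$. Let $\vartheta_c$ be a Gevrey cutoff that vanishes within distance $\varepsilon$ of $c$ and equals $1$ beyond distance $2\varepsilon$. Define $\vartheta_{c'}$ likewise. With $t_*$ from Lemma 3(b), let $\beta$ be a Gevrey cutoff equal to $1$ on $[-t_*,t_*]$ and supported in $(-t_*-1,t_*+1)$. For $u\in S_i$ and $u'\in S_j$, put

$$B_1(u^+,u^-)=\vartheta_c(u^-)\,a_i(u)\prod_{\tau>0}\big(1-\beta(\tau)q(\phi_\tau u)\big),$$

$$B_2(u'^+,u'^-)=\vartheta_{c'}(u'^+)\,a_j(u')\prod_{\tau<0}\big(1-\beta(\tau)q(\phi_\tau u')\big).$$

Let $g$ be large. If $t<0$, both sides of (b) vanish. If $t>0$, both cutoffs $\vartheta$ equal $1$ and $t>2t_*+2$, so (b) follows from Lemma 3(b). Extending $B_1$ and $B_2$ with small supports gives (c). The finitely many remaining edges form the finite set. ∎

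## 5. Trace class operators

Let $Z^\pm\subset\Omega$ be compact. Let $\psi$ and $\eta$ be real-analytic near $Z^+$ and $Z^-$ respectively, with values in $\Omega$ and derivatives of norm less than $1$. Let $W$ be Gevrey and supported in $Z^+\times Z^-$. For $k,l,k',l'\in\mathbb Z^d$, define

$$I(k,l;k',l')=\iint W(x,y)\,e^{2\pi i(k\cdot\psi(x)+l\cdot y-k'\cdot x-l'\cdot\eta(y))}\,dx\,dy,$$

$$T(k,l;k',l')=I(k,l;k',l')\,\exp\big(|k'|^{1/3}-|k|^{1/3}+|l|^{1/3}-|l'|^{1/3}\big).$$

**Lemma 7.** *There are $C,\varepsilon>0$ such that*

$$|T(k,l;k',l')|\le C\exp\big(-\varepsilon(|k|+|l|+|k'|+|l'|)^{1/3}\big).$$

*So $T=T[W,\psi,\eta]$ is trace class on $\ell^2(\mathbb Z^{2d})$.*

*Suppose that, with $Z^\pm$ fixed, $\psi$ and $\eta$ depend analytically on a real parameter $z$, and $W$ is jointly Gevrey in $(x,y,z,s)$ and holomorphic in $s$. Then $T$ is smooth in $z$ and holomorphic in $s$, in trace norm.*

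*Proof.* Choose $\theta_1<\theta_2<1$ and $t_1>0$ such that $|\operatorname{Im}\psi(x+iv)|\le\theta_1|v|$ for $x\in Z^+$ and real $|v|\le t_1$, and likewise for $\eta$. Suppose $D=|k'|-\theta_1|k|>0$. Fix $y$, put $\omega=k'/|k'|$, and set

$$I_j(t)=\int\partial_\omega^jW(x,y)\,e^{2\pi i(k\cdot\psi(x-it\omega)-k'\cdot(x-it\omega))}dx\qquad(0\le t\le t_1).$$

Then $|I_j(t)|\le C^{j+1}j!^2e^{-2\pi tD}$, and integration by parts gives $I_j'=iI_{j+1}$. Taylor's formula at $t_1$ yields

$$|I_0(0)|\le\sum_{j<n}\frac{t_1^j}{j!}|I_j(t_1)|+\int_0^{t_1}\frac{t^{n-1}}{(n-1)!}|I_n(t)|\,dt\le C_1^{n+1}n!^2D^{-n}.$$

Take $n$ to be a small multiple of $\sqrt D$. Argue in the same way in $y$, and take the geometric mean of the two bounds:

$$|I|\le C\exp\big(-\varepsilon(|k'|-\theta_1|k|)_+^{1/2}-\varepsilon(|l|-\theta_1|l'|)_+^{1/2}\big).$$

If $|k'|\le\theta_2|k|$, the factor $\exp(|k'|^{1/3}-|k|^{1/3})$ gives the required decay in $(k,k')$. Otherwise $D\ge(1-\theta_1/\theta_2)|k'|$, and the bound on $I$ gives it. The pair $(l',l)$ is handled identically.

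These bounds are locally uniform in the parameters. Derivatives in $z$ give integrals of the same form, multiplied by polynomials in $k$ and $l'$. ∎

Write the $i$-th chart of $F^+$ as $\prod_\nu\{\alpha_{i\nu}=1\}$, with $\alpha_{i\nu}\in V_\nu^*$. Let $v_{i\nu}(x)$ be the corresponding vectors representing $x$.

For edges in the finite part of $\mathcal E$, extend $w_e$ to $F^+\times F^-$ with support close to the original one. For cusp edges, use the extension in Proposition 6(b). For $e=(i,g,j)$, put

$$W_{e,s}(x,y)=w_e(gx,y)\prod_\nu\big|\alpha_{i\nu}(\rho_\nu(g)v_{j\nu}(x))\big|^{-s_\nu},\qquad T_e(s)=T[W_{e,s},\psi_e,\eta_e].$$

For the finite part, the hypotheses of Lemma 7 hold by (4). For a cusp family, let $Z^+$ be the first projection of $\operatorname{supp}B_2$, and $Z^-$ the second projection of $\operatorname{supp}B_1$. By (1) and Proposition 6, the hypotheses hold for all but finitely many edges. We move the exceptions to the finite part.

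For loxodromic $\gamma$, let $\mu_{\nu1}=e^{\ell_\nu(\gamma)},\mu_{\nu2},\dots$ be the eigenvalues of $\rho_\nu(\gamma)$, and put

$$\delta(\gamma)=\prod_\nu\prod_{j\ge2}(1-\mu_{\nu j}/\mu_{\nu1}).$$

By Proposition 5, each loxodromic class is represented by a cycle of nonzero weight. So (4) gives $\delta(\gamma)\ge(1-\theta)^d$.

**Lemma 8.** *For a cycle $\mathbf e$ in $\mathcal E$,*

$$\operatorname{tr}\big(T_{e_1}(s)\cdots T_{e_n}(s)\big)=w(\mathbf e)\,e^{-s\cdot\ell(\gamma_{\mathbf e})}\,\delta(\gamma_{\mathbf e})^{-2},$$

*where the right side means $0$ if $\gamma_{\mathbf e}$ is not loxodromic.*

*Proof.* The trace is an absolutely convergent sum of products of entries, in which the exponential weights cancel. Insert a factor $e^{-\varepsilon(|k|^2+|l|^2)}$ for each summation index. The sums become heat kernels on the torus, evaluated at

$$x_a-\psi_{e_{a+1}}(x_{a+1}),\qquad y_{a+1}-\eta_{e_a}(y_a)\qquad(a\in\mathbb Z/n),\tag{5}$$

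and integrated against $\prod_aW_{e_a,s}(x_a,y_a)$. The vectors (5) have length less than $\frac12$. So as $\varepsilon\to0$, the integral concentrates on their common zeros in the support.

At such a zero, $x_n$ is an attracting fixed point of $\gamma=\gamma_{\mathbf e}$ on $F^+$, and $y_1$ is one of $\gamma^{-1}$ on $F^-$. Parabolic and finite-order elements have only eigenvalues of modulus one. Hence $\gamma$ is loxodromic and $(x_n,y_1)=(\gamma^+,\gamma^-)$.

The zero is therefore unique, and the Jacobian of (5) there has modulus $\delta(\gamma)^2$. The factors $w_{e_a}$ multiply to $w(\mathbf e)$, and the remaining factors telescope to $e^{-s\cdot\ell(\gamma)}$. Conversely, if $w(\mathbf e)\ne0$, these fixed points do give a zero in the support. ∎

## 6. Summing over a cusp

Fix $\chi$ and a cusp family. Choose a torsion-free nilpotent subgroup $\Lambda$ of finite index in $P_c$ whose image under $\chi\oplus\bigoplus\rho_\nu$ has connected Zariski closure. It is a cocompact Zariski dense lattice in a simply connected nilpotent Lie group $\mathcal N$, on which we use exponential coordinates [Ra, Ch. II].

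A connected nilpotent linear algebraic group is the product of a torus and a unipotent group. So on $\Lambda$, each of our representations is a product $\rho^{ss}\rho^u$ of commuting representations. The first is a sum of unitary characters. The second extends to a unipotent polynomial representation of $\mathcal N$. Consequently:

$$\text{matrix coefficients on }\Lambda\text{ are finite sums of terms }\lambda(p)R(p),\tag{6}$$

with $\lambda$ a unitary character and $R$ a polynomial.

Split the family into finitely many cosets of $\Lambda$, and consider one of them, again written $\Lambda h$. Give $V_\nu$ an inner product invariant under $\rho_\nu^{ss}(\Lambda)$, and use Hilbert–Schmidt norms. The polynomials

$$Q_\nu(n)=\|\rho_\nu^u(n)\rho_\nu(h)\|^2\ge1\qquad(n\in\mathcal N)$$

satisfy $Q_\nu(p)=\|\rho_\nu(ph)\|^2$ on $\Lambda$. By (1), $z_\nu(p)=Q_\nu(p)^{-1/2}\rho_\nu(ph)$ tends to a rank one operator $E_\nu$ as $p\to\infty$.

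For fixed $p_0\in\Lambda$, $z_\nu(p_0p)$ has the same limit. Hence $\rho_\nu(p_0)E_\nu$ is a positive multiple of $E_\nu$. The multiple is an eigenvalue, so it equals $1$. Thus left multiplication by $\rho_\nu^{ss}(\Lambda)$ fixes $E_\nu$. By Zariski density, so does left multiplication by $\rho^u_\nu(\mathcal N)$.

Since $\Lambda$ is cocompact, it follows that $Q_\nu(n)\to\infty$ and $Q_\nu(n)^{-1/2}\rho^u_\nu(n)\rho_\nu(h)\to E_\nu$ as $n\to\infty$ in $\mathcal N$. A semialgebraic function that tends to zero at infinity does so at a power rate. So every polynomial is bounded by a constant times a power of $Q_1$, and for some $C,\varepsilon>0$,

$$\sum_{p\in\Lambda}Q_1(p)^{-C}<\infty,\qquad\big\|Q_\nu(n)^{-1/2}\rho^u_\nu(n)\rho_\nu(h)-E_\nu\big\|\le CQ_1(n)^{-\varepsilon}.\tag{7}$$

For $n=p\in\Lambda$, the last norm equals $\|z_\nu(p)-E_\nu\|$. Note also that $Q_1(n'n)\asymp Q_1(n)$ for $n'$ in a compact set.

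For $a>0$ let $\mathcal D_a=\{s\in\mathbb C^r:\operatorname{Re}s_\nu>-a\text{ for all }\nu\}$.

**Lemma 9.** *For a unitary character $\lambda$ and a polynomial $R$, the series $\sum_{p\in\Lambda}\lambda(p)R(p)\prod_\nu Q_\nu(p)^{-s_\nu}$ extends meromorphically to $\mathbb C^r$.*

*Proof.* We may take $R$ real. Put $F_s=R\prod Q_\nu^{-s_\nu}$. For $Y$ in the Lie algebra of $\mathcal N$, write $YF(n)=\frac{d}{dt}F(\exp(tY)n)|_{t=0}$.

Since $d\rho_\nu^u(Y)E_\nu=0$, estimate (7) gives $(Y_1\cdots Y_jQ_\nu)/Q_\nu=O(Q_1^{-\varepsilon})$ for every $j\ge1$. By unipotence, there is $j_0$ such that any $j_0$ derivatives annihilate $R$ and all $Q_\nu$. So each nonzero term in the Leibniz expansion of $Y_1\cdots Y_jF_s$ contains at least $j/j_0-1$ of these quotients. Locally uniformly in $s\in\mathcal D_a$, we get

$$|Y_1\cdots Y_jF_s|\le C_j(s)\,Q_1^{\,C(a)-\varepsilon j/j_0},\tag{8}$$

with $C(a)$ independent of $j$.

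Suppose $\lambda(p_0)\ne1$ for some $p_0=\exp Y\in\Lambda$. Put $\Delta F(n)=F(p_0n)-F(n)$. For large $\operatorname{Re}s_\nu$,

$$\sum_p\lambda(p)F_s(p)=(\lambda(p_0)^{-1}-1)^{-j}\sum_p\lambda(p)\Delta^jF_s(p).$$

The function $\Delta^jF_s$ is an average of bounded left translates of $Y^jF_s$. By (7) and (8), the right side is holomorphic on $\mathcal D_a$ when $j$ is large.

Now suppose $\lambda=1$. Let $\mathcal L=\sum Y_i^2$ for a basis $(Y_i)$ of the Lie algebra. On the compact manifold $\mathcal N/\Lambda$, with its invariant probability measure, $\mathcal L$ is elliptic and self-adjoint, and its kernel is the constants. For large $j$, Sobolev embedding and the Riesz representation theorem give $G_j\in L^2(\mathcal N/\Lambda)$ such that $\Phi(\Lambda)=\int\Phi+\int G_j\mathcal L^j\Phi$ for all smooth $\Phi$. Apply this to $\Phi(n\Lambda)=\sum_pF_s(np)$:

$$\sum_pF_s(p)=\int_{\mathcal N}F_s+\int_{\mathcal N}G_j\,\mathcal L^jF_s.$$

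By (7) and (8), the last integral is holomorphic on $\mathcal D_a$ when $j$ is large.

It remains to continue $\int F_s$. Compactify $\mathcal N$ to a sphere by stereographic projection. The functions $1/Q_\nu$ are bounded and rational. So is $RQ_1^{-k}$ times the Jacobian, for large $k$. By Hironaka's theorem (see [At]), after a proper analytic modification all numerators and denominators, and the Jacobian of the modification, are locally monomials times units. The integral becomes a finite sum of integrals

$$\int_{t_1,t_2,\dots>0}\ \prod_it_i^{\,A_i(s)}\,b(t,s)\,dt.$$

Here $b$ is smooth, compactly supported in $t$, and entire in $s$. Each $A_i$ is affine, and is either nonconstant or a nonnegative constant. Repeated integration by parts continues these integrals meromorphically to $\mathbb C^r$. ∎

Let $L(s)$ be the block operator whose $(i,j)$ block is

$$\sum_{e=(i,g,j)\in\mathcal E}T_e(s)\otimes\chi(g).$$

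**Proposition 10.** *This series converges in trace norm when all $\operatorname{Re}s_\nu$ are large, and $\det(1-L(s))$ extends meromorphically to $\mathbb C^r$.*

*Proof.* Each $T_e(s)$ is entire. Consider a coset $\Lambda h$ as above. For $z=(z_\nu)\in\bigoplus\operatorname{End}V_\nu$ near $E=(E_\nu)$, let $\psi_z$ and $\eta_z$ be the projective maps induced by $z$ and by its transpose. By Proposition 6, they are defined near $Z^+$ and $Z^-$ and take values in $\Omega$. At $z=E$ they are the constant maps $c$ and $c'$. Put

$$W_{z,s}(x,y)=B_1(\psi_zx,y)\,B_2(x,\eta_zy)\prod_\nu|\alpha_{i\nu}(z_\nu v_{j\nu}(x))|^{-s_\nu}.$$

By Lemma 7, $\mathcal T(z,s)=T[W_{z,s},\psi_z,\eta_z]$ is smooth in $z$ and entire in $s$. For all but finitely many $p$,

$$T_{(i,ph,j)}(s)=\mathcal T(z(p),s)\prod_\nu Q_\nu(p)^{-s_\nu/2}.$$

Together with (6) and (7), this proves convergence.

Each derivative $\partial_z^\beta\mathcal T(E,s)$ has finite rank, bounded independently of $s$. Indeed, since $\psi_E$ and $\eta_E$ are constant, the chain rule writes the differentiated integrand as a finite sum of products $f_1(x,k',l')f_2(y,k,l)$. The number of terms does not depend on $s$, and each term integrates to a matrix of rank at most one.

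Given $a$, expand $\mathcal T(z,s)$ at $z=E$ with remainder $O(\|z-E\|^J)$. By (7), the remainders sum to a holomorphic trace class function on $\mathcal D_a$ if $J$ is large. In each Taylor term, the sum over $p$ involves only the entries of

$$(z(p)-E)^\beta\,\chi(ph)\prod_\nu Q_\nu(p)^{-s_\nu/2}.$$

These sums are meromorphic, by (6) and Lemma 9. Hence $L$ extends to $\mathcal D_a$ as a finite sum

$$L(s)=L_0(s)+\sum_{b\ge1}\varphi_b(s)L_b(s).$$

All $L_b$ are holomorphic and trace class, the $\varphi_b$ are scalar meromorphic functions, and the $L_b$ with $b\ge1$ have bounded rank.

The function $\det(1-L_0(s)-\sum t_bL_b(s))$ is a polynomial in the $t_b$ of bounded degree, with coefficients holomorphic in $s$. Substituting $t_b=\varphi_b(s)$ gives a meromorphic function on $\mathcal D_a$. Since $a$ is arbitrary, the proposition follows. ∎

## 7. Proof of Theorem B

**Convergence.** This is the tranche estimate of [DM] in our setting. For $e=(i,g,j)$ with $w_e\not\equiv0$, let $t_e\ge t_0$ be the infimum of its transition times. Lemma 1 gives $\|\rho_1(g)\|\le Ce^{t_e}$. By (6), (7) and the bound $t_e\ge t_0$,

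$$\|\chi(g)\|\le e^{Ct_e},\qquad\sum_ee^{-xt_e}\to0\quad\text{as }x\to+\infty.$$

Along a cycle of nonzero weight, the transition times sum to $\ell_1(\gamma_{\mathbf e})$. Proposition 5 therefore gives $\ell_1(\gamma)\ge t_0$ and $|\operatorname{tr}\chi(\gamma)|\le(\dim\chi)e^{C\ell_1(\gamma)}$. For large $x$ it also gives

$$\sum_{[\gamma]}\frac{e^{-x\ell_1(\gamma)}}{n(\gamma)}\le\sum_{n\ge1}\frac1n\Big(\sum_ee^{-xt_e}\Big)^n<\infty.$$

So, for some $C'$, the series defining $\zeta(s,\chi)$ converges absolutely on the convex set

$$\mathcal U=\{s:\operatorname{Re}s\cdot\ell(\gamma)\ge C'\ell_1(\gamma)\text{ for all loxodromic }\gamma\}.$$

The norm bound with $\chi=\rho_\nu$ also shows that $0<\ell_\nu\le C\ell_1$.

**Continuation.** Let all $\operatorname{Re}s_\nu$ be large. By Lemma 8 and the bounds above, $\sum_n|\operatorname{tr}L(s)^n|/n<\infty$. So the identity $\det(1-tL)=\exp(-\sum t^n\operatorname{tr}L^n/n)$, valid for small $t$, holds at $t=1$. Lemma 8 and Proposition 5 give

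$$D(s,\chi):=\det(1-L(s))=\exp\Big(-\sum_{[\gamma]}\frac{\operatorname{tr}\chi(\gamma)\,e^{-s\cdot\ell(\gamma)}}{n(\gamma)\,\delta(\gamma)^2}\Big).$$

By Proposition 10, $D(\cdot,\chi)$ is meromorphic on $\mathbb C^r$ for every non-expanding $\chi$. It is not identically zero.

Differentiating $\det(1-t\rho_\nu(\gamma))$ at $t=1/\mu_{\nu1}$ gives

$$\prod_{j\ge2}\Big(1-\frac{\mu_{\nu j}}{\mu_{\nu1}}\Big)=\sum_{k\ge1}(-1)^{k-1}k\,e^{-k\ell_\nu(\gamma)}\operatorname{tr}\wedge^k\rho_\nu(\gamma).$$

Hence $\delta(\gamma)^2$ is a finite sum $\sum_jn_je^{-\mathbf k_j\cdot\ell(\gamma)}\operatorname{tr}\chi_j(\gamma)$, with $n_j\in\mathbb Z$ and $\mathbf k_j\in\mathbb Z^r$. Each $\chi_j$ is a tensor product of exterior powers of the $\rho_\nu$, so it is non-expanding. Therefore

$$\zeta(s,\chi)=\prod_jD(s+\mathbf k_j,\chi\otimes\chi_j)^{n_j}$$

is meromorphic on $\mathbb C^r$.

Finally, suppose $b\cdot\ell\ge\varepsilon\ell_1$. Then $zb$ lies in the interior of $\mathcal U$ for large $\operatorname{Re}z$, and there $\zeta$ is holomorphic and given by its series. So the line $\mathbb Cb$ is not contained in the polar set, and the restriction of $\zeta$ to it is meromorphic. ∎

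## 8. Proof of Theorem A

A geometrically finite $\Gamma\subset G$ is hyperbolic relative to its maximal parabolic subgroups, and $\partial$ is its limit set [Bo].

Let $\rho=\wedge^{\dim\mathfrak n}\operatorname{Ad}$. Its top $H$-weight space is the line $\wedge^{\dim\mathfrak n}\mathfrak n$, which is preserved by $MAN$. The sum of the other weight spaces is preserved by the opposite parabolic subgroup. The translates of these two subspaces define $\xi$ and $\xi^*$. They are transverse because $G$ acts transitively on pairs of distinct boundary points. The Cartan decomposition gives the convergence property.

So $\rho|_\Gamma$ is relatively $P_1$-Anosov, and $\ell_1$ is a positive multiple of $\ell$. By Theorem B, $\zeta(s;1,\chi)$ is meromorphic for every non-expanding $\chi$. Since $\ell$ is bounded away from zero, §7 also gives the convergence asserted in Theorem A.

Every finite-dimensional representation $\tau$ of $G$ is non-expanding on $\Gamma$. Indeed, parabolic elements are conjugate into $MN$, and $\tau(mn)$ is block triangular with the same eigenvalues as $\tau(m)$.

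**Lemma 11.** *For every $\sigma$ and $J>0$, there are finitely many $n_j\in\mathbb Z$, $b_j\in\mathbb R$ and finite-dimensional representations $\tau_j$ of $G$ such that, uniformly for $m\in M$ and $t\ge0$,*

$$\operatorname{tr}\sigma(m)=\sum_jn_je^{-b_jt}\operatorname{tr}\tau_j(m\exp tH)+O(e^{-Jt}).$$

*Proof.* We may assume that $\sigma$ is irreducible. Since $N$ is unipotent, Chevalley's theorem gives a complex representation $V$ of $G$ with a vector whose stabilizer is exactly $N$. The compact group $M$ therefore acts faithfully on the invariants $V^N$. So $\sigma$ occurs in the $N$-invariants of some $V^{\otimes k}\otimes\bar V^{\otimes l}$. Choose a copy $V_\sigma$ of $\sigma$ there on which $H$ acts by a real scalar $b$.

The subspace $\tau=U(\bar{\mathfrak n})V_\sigma$ is invariant under the Lie algebra and under $M$. It is therefore invariant under $G=MG^0$. Its weight-$b$ space is $V_\sigma$, and its other weights lie in $b-\mathbb Z_{>0}$. Thus

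$$\operatorname{tr}\sigma(m)=e^{-bt}\operatorname{tr}\tau(m\exp tH)-\sum_{j\ge1}e^{-jt}\operatorname{tr}\sigma_j(m)$$

for finitely many representations $\sigma_j$ of $M$. Apply the same identity to their irreducible constituents, and iterate. ∎

Insert Lemma 11 into the definition of $\zeta(s;\sigma,\chi)$. This gives

$$\zeta(s;\sigma,\chi)=e^{h_J(s)}\prod_j\zeta(s+b_j;1,\chi\otimes\tau_j)^{n_j},$$

where $h_J$ is holomorphic for $\operatorname{Re}s>C-J$, with $C$ independent of $J$. Letting $J\to\infty$ continues $\zeta(s;\sigma,\chi)$ to $\mathbb C$.

For $Z$, use the expansion

$$\det\big(1-\operatorname{Ad}(m_\gamma a_\gamma)|_{\bar{\mathfrak n}}\big)^{-1}=\sum_{0\le k<J}e^{-k\ell(\gamma)}\operatorname{tr}\sigma'_k(m_\gamma)+O(e^{-J\ell(\gamma)}),$$

where $\sigma_k'$ is the representation of $M$ on the weight $-k$ part of the symmetric algebra of $\bar{\mathfrak n}$. It shows that $Z(s;\sigma,\chi)$ equals $\prod_{k<J}\zeta(s+k;\sigma\otimes\sigma'_k,\chi)$ times a function holomorphic for $\operatorname{Re}s>C-J$. Letting $J\to\infty$ completes the proof. ∎

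**Remark on torsion** (not used above). Friedman [Fm] states that cuspidal elliptic elements give the Selberg zeta function of $PSL_2(\mathbb Z[e^{2\pi i/3}])$ branch points. Theorem A says that $Z$ has none. As a separate check, in the trace formula the parabolic and cuspidal elliptic classes of this group contribute, apart from multiples of $g(0)$,

$$\frac16\sum_{t=0,\pm2\pi/3}\int_0^\infty\frac{g(x)\sinh x}{\cosh x-\cos t}\,dx,$$

where $g$ is the test function and the term $t=0$ is regularized. All three terms have the same sign. The resulting residues of $Z'/Z$ are $-\frac13(1+2\cos\frac{2\pi n}3)$ for $n\ge1$, and these are integers.

## References

[At] M. Atiyah, *Resolution of singularities and division of distributions*, Comm. Pure Appl. Math. 23 (1970).

[BCLS] M. Bridgeman, R. Canary, F. Labourie, A. Sambarino, *The pressure metric for Anosov representations*, Geom. Funct. Anal. 25 (2015).

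[BG] D. Borthwick, C. Guillarmou, *Upper bounds for the number of resonances on geometrically finite hyperbolic manifolds*, arXiv:1303.7471.

[BJP] D. Borthwick, C. Judge, P. Perry, *Selberg's zeta function and the spectral geometry of geometrically finite hyperbolic surfaces*, Comment. Math. Helv. 80 (2005).

[Bo] B. Bowditch, *Geometrical finiteness with variable negative curvature*, Duke Math. J. 77 (1995); *Relatively hyperbolic groups*, Internat. J. Algebra Comput. 22 (2012).

[BO] U. Bunke, M. Olbrich, *Group cohomology and the singularities of the Selberg zeta function associated to a Kleinian group*, Ann. of Math. 149 (1999).

[CZZ] R. Canary, T. Zhang, A. Zimmer, *Patterson–Sullivan measures for relatively Anosov groups*, arXiv:2308.04023.

[DM] A. Deitmar, F. Monheim, *Eisenstein series with non-unitary twists*, arXiv preprint (2016).

[DMS] B. Delarue, D. Monclair, A. Sanders, *Locally homogeneous Axiom A flows I: projective Anosov subgroups and exponential mixing*, arXiv preprint (2024).

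[DP] M. Doll, A. Pohl, *The divisor of the twisted Selberg zeta function*, arXiv:2607.14981.

[Ei] M. Eichler, *Grenzkreisgruppen und kettenbruchartige Algorithmen*, Acta Arith. 11 (1965).

[Fm] J. Friedman, *The Selberg trace formula and Selberg zeta-function for cofinite Kleinian groups with finite-dimensional unitary representations*, arXiv:math/0410067.

[FP] K. Fedosova, A. Pohl, *Meromorphic continuation of Selberg zeta functions with twists having non-expanding cusp monodromy*, arXiv:1709.00760.

[Fr] D. Fried, *The zeta functions of Ruelle and Selberg I*, Ann. Sci. École Norm. Sup. 19 (1986).

[GLW] Y. Guedes Bonthonneau, T. Lefeuvre, T. Weich, *The spectrum of Anosov representations*, arXiv:2603.24519.

[GM] C. Guillarmou, R. Mazzeo, *Resolvent of the Laplacian on geometrically finite hyperbolic manifolds*, arXiv:1002.2165.

[GP] Y. Gon, J. Park, *The zeta functions of Ruelle and Selberg for hyperbolic manifolds with cusps*, Math. Ann. 346 (2010).

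[Gu] L. Guillopé, *Fonctions zêta de Selberg et surfaces de géométrie finie*, Adv. Stud. Pure Math. 21 (1992).

[GW] R. Gangolli, G. Warner, *Zeta functions of Selberg's type for some noncompact quotients of symmetric spaces of rank one*, Nagoya Math. J. 78 (1980).

[Je] M. Jézéquel, *Local and global trace formulae for smooth hyperbolic diffeomorphisms*, J. Spectr. Theory 10 (2020).

[Ko] H. Komatsu, *The implicit function theorem for ultradifferentiable mappings*, Proc. Japan Acad. Ser. A 55 (1979).

[Ma] D. Mayer, *On the thermodynamic formalism for the Gauss map*, Comm. Math. Phys. 130 (1990).

[Pf] J. Pfaff, *Selberg zeta functions on odd-dimensional hyperbolic manifolds of finite volume*, arXiv:1205.1754.

[Po] A. Pohl, *Some aspects of the spectral theory with twisting representations*, arXiv:2607.22164.

[PP] S. Patterson, P. Perry, *The divisor of Selberg's zeta function for Kleinian groups*, Duke Math. J. 106 (2001).

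[PW] A. Pohl, P. Wabnitz, *Selberg zeta functions, cuspidal accelerations, and existence of strict transfer operator approaches*, arXiv:2209.05927.

[Ra] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[Rg] H. H. Rugh, *The correlation spectrum for hyperbolic analytic maps*, Nonlinearity 5 (1992).

[Ru] D. Ruelle, *Zeta-functions for expanding maps and Anosov flows*, Invent. Math. 34 (1976).

[Tu] P. Tukia, *Conical limit points and uniform convergence groups*, J. Reine Angew. Math. 501 (1998).

[ZZ] F. Zhu, A. Zimmer, *Relatively Anosov representations via flows I: theory*, arXiv:2207.14737.
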